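\documentclass[10pt]{amsart}
\usepackage{amssymb,amsthm,amsmath}
\usepackage[colorlinks]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\qb}[2]{\genfrac{[}{]}{0pt}{}{#1}{#2}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\title[ ]{Completeness of edge states in the Hofstadter model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the spectral type of the critical almost Mathieu operator on the half-line, for all irrational frequencies and all boundary conditions. For almost every phase it is pure point, and the spectral measure gives no weight to the essential spectrum. The same holds on the line with a single impurity of any nonzero strength, although without the impurity the spectrum is singular continuous for every phase. It follows that the Hofstadter Hamiltonian on a half-plane has purely absolutely continuous spectrum at every irrational flux, and that its edge states are complete. The proof is based on a uniform bound of Chambers type, which we establish for all irrational frequencies.
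\end{abstract}
\maketitle

\section{Introduction}

An electron on the square lattice in a magnetic field of irrational flux provides the best known singular spectrum in solid state physics, a section of the Hofstadter butterfly \cite{hof}. Physical samples, however, have boundaries. It has been understood since the works of Halperin \cite{hal} and Hatsugai \cite{hat} that a boundary creates edge states, whose energies cross the gaps of the bulk spectrum. At rational flux these states span only a part of the Hilbert space, and the rest consists of Bloch waves scattered by the edge. At irrational flux the gaps exhaust the energy axis up to a set of measure zero, and a basic question is whether anything is then left of the bulk. Does the half-plane Hamiltonian retain singular spectrum on the butterfly, or are the edge states complete?

In this paper we show that they are complete, for {\it every} irrational flux. In particular, the half-plane Hamiltonian has no singular spectrum at all.

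The Fourier transform along the edge reduces the question to the critical almost Mathieu operator on $\ell^2(\Z)$,
\begin{equation}\label{amo}
(H_\theta u)_n=u_{n+1}+u_{n-1}+v_nu_n,\qquad v_n=2\cos2\pi(\theta+n\alpha),
\end{equation}
and to its restriction $H^+_\theta$ to $\ell^2(\Z_+)$, $\Z_+=\{0,1,\dots\}$. The frequency $\alpha\in(0,1)\setminus\mathbb{Q}$ is the flux, and the phase $\theta\in\T=\R/\Z$ is the momentum along the edge. We denote by $\Pi$ the projection onto $\delta_0$. Then $H^+_\theta+g\Pi$ is the half-line operator with boundary condition $u_{-1}=gu_0$, and $H_\theta+g\Pi$ is the operator on the line with one impurity.

On the line and without the impurity, the spectral type is completely known. The spectrum $\Sigma$ of $H_\theta$ does not depend on $\theta$, and has zero Lebesgue measure by the theorems of Last \cite{last} and Avila--Krikorian \cite{ak}. Jitomirskaya \cite{jit} proved that there are no eigenvalues for any $\theta$. Thus $H_\theta$ is always purely singular continuous.

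Much less has been known in the presence of a boundary. For continuum Landau Hamiltonians with an edge, absolute continuity in suitable energy intervals follows from positive commutator estimates \cite{dp,fgw}. On the lattice, the bulk-edge correspondence \cite{krs} forces absolutely continuous spectrum to fill every gap with nonzero Hall conductance \cite{bw}; see also \cite{by} for mobility gaps. These results do not describe the spectral measure of the set $\Sigma$ itself. In one dimension, spectral averaging \cite{sw} shows that for fixed $\theta$ the spectral measure of $H^+_\theta+g\Pi$ vanishes on $\Sigma$ for almost every $g$. This says nothing about a prescribed $g$, in particular about the value $g=0$ that corresponds to the half-plane. The distinction is real, since for $g=0$ there are phases with purely singular continuous spectrum (Remark \ref{rem}). To our knowledge, the almost sure spectral type of $H^+_\theta$ has not been determined before for any irrational $\alpha$.

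What has to replace the averaging in $g$ is averaging in $\theta$, on which the operator depends neither monotonically nor through finitely many sites. Our argument has two independent parts. In the first, we call a site resonant if the decaying solution satisfies the boundary condition there. Singular spectrum can only be produced at such sites, and an algebraic argument shows that, outside a countable set of energies, an orbit contains at most four of them. On the other hand, absence of eigenvalues on the line forces solutions to spread over many sites. As a result, the averaged spectral measure of $[E-\varepsilon,E+\varepsilon]$ is typically $o(L(E+i\varepsilon))$, where $L$ is the Lyapunov exponent. This refines an estimate of the kind familiar from Kotani theory \cite{sim,ds}, which has $O$ in place of $o$.

In the second part we cover $\Sigma$ by small intervals for which the numbers $L(E+i\varepsilon)$ have a {\it bounded} sum. Any unbounded loss here would destroy the argument. The cover is produced by monic polynomials of large degree that are uniformly bounded on $\Sigma$. For rational frequencies such a polynomial is given by the Chambers formula \cite{cha}. For irrational ones we use the chiral representation of \eqref{amo} \cite{mz,wz,bjk}, whose orthogonal polynomials were recently studied by Qu--Wang \cite{qw} and Li--You \cite{ly}. A bound on these polynomials was obtained in \cite{ly}, and it is uniform when the next partial quotient of $\alpha$ is at least of the order of the logarithm of the degree. We remove the logarithm. This is what allows us to treat all frequencies, including the golden mean.

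\section{Main results}

Our first result describes the half-line operator.

\begin{theorem}\label{half}
Let $\alpha$ be irrational and $g\in\R$. Then for almost every $\theta$ the spectral projection of $H^+_\theta+g\Pi$ on $\Sigma$ is zero. Thus $H^+_\theta+g\Pi$ has an orthonormal basis of exponentially decaying eigenfunctions, whose eigenvalues are isolated and lie outside $\Sigma$.
\end{theorem}

It is not necessary to cut the line. An arbitrarily weak impurity has the same effect.

\begin{theorem}\label{imp}
Let $\alpha$ be irrational and $g\in\R\setminus\{0\}$. Then for almost every $\theta$ the conclusions of Theorem \ref{half} hold for the operator $H_\theta+g\Pi$ on $\ell^2(\Z)$, and $\delta_0$ is a cyclic vector for it.
\end{theorem}

\begin{remark}\label{rem}
Some phases have to be excluded in Theorem \ref{half}. For $\theta=\alpha$ the potential is even about the site $-1$, and $H^+_\theta$ is unitarily equivalent to the restriction of $H_\theta$ to the sequences that are odd about this site. It is therefore purely singular continuous. We do not determine the exceptional set. Its complement is a dense $G_\delta$, because the spectral measure of the closed set $\Sigma$ is an upper semicontinuous function of $\theta$.
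\end{remark}

Write $e(x)=e^{2\pi ix}$. The Hofstadter Hamiltonian on $\ell^2(\Z^2)$ is
\[
(\mathcal H\psi)(x,y)=\psi(x+1,y)+\psi(x-1,y)+e(x\alpha)\psi(x,y-1)+e(-x\alpha)\psi(x,y+1).
\]
Let $\mathcal H^+$ be its restriction to the half-plane $x\geq0$, and let $\chi$ be the indicator of the line $x=0$.

\begin{corollary}\label{plane}
Let $\alpha$ be irrational. Let $\mathcal K$ be either $\mathcal H^++g\chi$ with $g\in\R$, or $\mathcal H+g\chi$ with $g\in\R\setminus\{0\}$. Then
\begin{enumerate}
\item[i)] $\mathcal K$ has purely absolutely continuous spectrum. In particular, its spectral projection on $\Sigma$ is zero.
\item[ii)] Every state stays near the line $x=0$ for all times: for each square summable $\psi$,
\[
\lim_{R\to\infty}\ \sup_{t\in\R}\ \|1_{\{|x|>R\}}\,e^{-it\mathcal K}\psi\|=0 .
\]
\end{enumerate}
\end{corollary}

We now state the polynomial bound. Let $\alpha=[0;a_1,a_2,\dots]$, with continued fraction approximants $p_n/q_n$. Set $b_k=2\sin\pi k\alpha$, and define monic polynomials by
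\begin{equation}\label{rec}
D_0=1,\qquad D_1=E,\qquad D_{m+1}=ED_m-b_m^2D_{m-1}.
\end{equation}

\begin{theorem}\label{poly}
For every $\Lambda\geq1$ there is $C(\Lambda)<\infty$ such that
\begin{equation}\label{cond}
\max(a_1,\dots,a_n)\leq\Lambda a_{n+1}
\end{equation}
implies $\sup_{E\in\Sigma}|D_{q_n}(E)|\leq C(\Lambda)$.
\end{theorem}

For every irrational $\alpha$ there is a $\Lambda$ for which \eqref{cond} holds for infinitely many $n$. If the partial quotients are bounded we take $\Lambda=\sup a_k$, and otherwise $\Lambda=1$.

\begin{remark}
In \cite[Lemma 5.2]{ly} the same supremum is bounded by $\big(2+Ca^{-1}(2q_n)^{C/a}\ln(2q_n)\big)^2$, where $a=a_{n+1}$, provided that $a\geq C\ln(2+\max_{k\leq n}a_k)$. Frequencies of bounded type are out of reach of that estimate. In the terminology of Chebyshev polynomials (see \cite{csz}), Theorem \ref{poly} says that the Widom factors of $\Sigma$ are always bounded along a subsequence.
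\end{remark}

Section \ref{prel} fixes the notation and recalls the known facts that we use. Resonant sites are counted in Section \ref{res}, and in Section \ref{upper} we derive the local bound on the spectral measure. Theorem \ref{poly} is proved in Section \ref{bounded}, with two computations postponed to the Appendices. Theorems \ref{half} and \ref{imp} are proved in Section \ref{cover}, and Corollary \ref{plane} in Section \ref{cor}.

\section{Preliminaries}\label{prel}

Fix an irrational $\alpha$. We need two nontrivial facts about the operator on the line.

\begin{lemma}[\cite{last,ak,jit}]\label{known}
The set $\Sigma$ has zero Lebesgue measure. For every $\theta$ and $E$, the equation $H_\theta u=Eu$ has no nonzero solution in $\ell^2(\Z)$.
\end{lemma}

For the standard material below see \cite{df}. The Lyapunov exponent is given by the Thouless formula
\begin{equation}\label{thou}
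L(z)=\int\ln|z-x|\,dN(x),\qquad z\in\C,
\end{equation}
where the density of states $N$ is a probability measure on $\Sigma\subset[-4,4]$. It is nonnegative on $\C$, and positive and harmonic on $\C\setminus\Sigma$.

We treat the two main theorems together, and write $K_\theta$ for the operator under consideration:
\begin{description}
\item[Case 1] $K_\theta=H^+_\theta+g\Pi$, with $g\in\R$ fixed.
\item[Case 2] $K_\theta=H_\theta+g\Pi$, with $g\in\R\setminus\{0\}$ fixed.
\end{description}
Let $\mu_\theta$ be the spectral measure of $K_\theta$ and $\delta_0$. For $z=E+i\varepsilon$, $\varepsilon>0$, set
\[
F(\theta,z)=\langle\delta_0,(K_\theta-z)^{-1}\delta_0\rangle,\qquad \rho=\int_\T\mu_\theta\,d\theta,
\]
\begin{equation}\label{Phi}
\Phi(z)=\int_\T\im F(\theta,z)\,d\theta=\int\frac{\varepsilon\,d\rho(x)}{(x-E)^2+\varepsilon^2}.
\end{equation}
Our main task is to show that $\rho(\Sigma)=0$.

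By a solution we mean a complex sequence on $\Z$ satisfying $H_\theta u=zu$. The Wronskian $W(u,\tilde u)=u_{n-1}\tilde u_n-u_n\tilde u_{n-1}$ of two solutions does not depend on $n$. For $\varepsilon>0$, let $u$ and $\tilde u$ be nonzero solutions that are square summable at $+\infty$ and $-\infty$, respectively. They are unique up to constant factors and have no zeros. Define
\[
w(\theta,z)=\frac{|u_0|^2}{\sum_{k\geq0}|u_k|^2},\qquad\text{so that}\qquad w(\theta+n\alpha,z)=\frac{|u_n|^2}{\sum_{k\geq n}|u_k|^2}.
\]

\begin{lemma}\label{basic}
For $z=E+i\varepsilon$ with $\varepsilon>0$,
\begin{equation}\label{wbounds}
\varepsilon\im F(\theta,z)\leq w(\theta,z),\qquad \int_\T w(\theta,z)\,d\theta\leq2L(z).
\end{equation}
Moreover, in Cases 1 and 2 respectively,
\begin{equation}\label{invF}
\frac1{F(\theta+n\alpha,z)}=g-\frac{u_{n-1}}{u_n},\qquad\quad
\frac1{F(\theta+n\alpha,z)}=g-\frac{W(u,\tilde u)}{u_n\tilde u_n}.
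\end{equation}
\end{lemma}

\begin{proof}
Let $\varphi=(K_\theta-z)^{-1}\delta_0$. It is a multiple of $u$ on $n\geq0$ and, in Case 2, a multiple of $\tilde u$ on $n\leq0$. Since $F=\varphi_0$, dividing the equation for $\varphi$ at the origin by $\varphi_0$ gives \eqref{invF} for $n=0$. The general case follows by shifting.

We have $\varepsilon\|\varphi\|^2=\im F\leq|\varphi_0|$. Hence $\varepsilon\im F=\varepsilon^2\|\varphi\|^2\leq|\varphi_0|^2/\|\varphi\|^2\leq w$. In particular, $\ln w$ is bounded in $\theta$. Finally,
\[
1-w(\theta,z)=\Big|\frac{u_1}{u_0}\Big|^2\frac{w(\theta,z)}{w(\theta+\alpha,z)},
\]
and $\int\ln|u_1/u_0|\,d\theta=-L(z)$, see \cite{sim}. Therefore $\int w\leq-\int\ln(1-w)=2L(z)$.
\end{proof}

Let $\|x\|=\operatorname{dist}(x,\Z)$ for real $x$. Recall that $q_{m+2}\geq2q_m$, and
\begin{equation}\label{cf}
|q_m\alpha-p_m|<\frac1{q_{m+1}}\leq\frac1{a_{m+1}q_m},\qquad \|k\alpha\|>\frac1{2q_m}\quad\text{for }0<|k|<q_m.
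\end{equation}
For a function $f$ on $\T$ we write $S_tf(y)=\sum_{k=0}^{t-1}f(y+k\alpha)$. The Denjoy--Koksma inequality \cite{her} states that $|S_{q_m}f-q_m\int f|\leq\operatorname{Var}f$.

\section{Resonant sites}\label{res}

In this section the energy $E$ is real. The following definition is modeled on the vanishing of \eqref{invF}.

\begin{definition}
In Case 1, a site $n$ is {\it resonant} for a nonzero solution $u$ if $u_{n-1}=gu_n$. In Case 2, it is {\it resonant} for a pair $u,\tilde u$ of nonzero solutions if $W(u,\tilde u)=gu_n\tilde u_n$.
\end{definition}

\begin{theorem}\label{four}
There is a countable set $\mathcal E\subset\R$ such that for every $E\notin\mathcal E$ and every $\theta$, any nonzero solution (in Case 2, any pair of nonzero solutions) has at most four resonant sites.
\end{theorem}

Let $I\subset\Z$ be finite. We say that a polynomial $Q$ in independent variables $E$ and $v_j$, $j\in\Z$, has {\it type $I$} if its homogeneous part of top degree is a nonzero constant times a product of factors $E-v_j$ with $j\in I$. The product may be empty, and factors may be repeated. Substituting $v_j=2\cos2\pi(\theta+j\alpha)$, we regard $Q$ as a function of $(\theta,E)$.

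\begin{lemma}\label{type}
If $Q$ has type $I$, then for each $E$ it vanishes for finitely many $\theta\in\T$. Two polynomials of disjoint types have finitely many common zeros $(\theta,E)$.
\end{lemma}

\begin{proof}
Put $\zeta=e(\theta)$, so that $v_j=\zeta e(j\alpha)+\zeta^{-1}e(-j\alpha)$, and let $\zeta$ vary in $\C\setminus\{0\}$. If $Q$ has degree $d$, then it is a polynomial of degree $d$ in $E$ with constant leading coefficient $c\neq0$, and its other coefficients are Laurent polynomials in $\zeta$. After the substitution $E=\zeta x$,
\[
\zeta^{-d}Q\longrightarrow c\prod_j\big(x-e(j\alpha)\big)\qquad\text{as }\zeta\to\infty,
\]
coefficientwise in $x$. The limit is nonzero at $x=0$, so for fixed $E$ the Laurent polynomial $Q$ is not identically zero. This is the first statement.

The numbers $e(j\alpha)$ are distinct. Hence, for large $|\zeta|$, two polynomials of disjoint types have no common root $E$. If neither of them is constant, their resultant with respect to $E$ is thus a nonzero Laurent polynomial in $\zeta$. So common zeros occur for finitely many $\zeta$, and for each of them there are finitely many $E$.
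\end{proof}

\begin{lemma}\label{eqs}
In Case 1, if $n_1<n_2$ are resonant, then $(\theta,E)$ is a zero of a polynomial of type $[n_1,n_2)$. In Case 2, if $W(u,\tilde u)\neq0$ and $n_1<n_2<n_3$ are resonant, then $(\theta,E)$ is a zero of a polynomial of type $[n_1,n_3)$. These polynomials depend only on $g$ and the sites.
\end{lemma}

\begin{proof}
Case 1. Normalize $u_{n_1}=1$, so that $u_{n_1-1}=g$. For $k\geq n_1$, $u_k$ is a polynomial with top part $\prod_{n_1\leq j<k}(E-v_j)$. Thus $u_{n_2-1}-gu_{n_2}$ has type $[n_1,n_2)$, both for $g\neq0$ and for $g=0$.

Case 2. For $n<m$, let $d(n,m)$ be the value at $m$ of the solution that equals $0$ at $n$ and $1$ at $n+1$. It is a polynomial with top part $\prod_{n<j<m}(E-v_j)$, and
\[
u_n\tilde u_m-u_m\tilde u_n=W(u,\tilde u)\,d(n,m).
\]
At a resonant site we have $u_n\neq0$ and $\tilde u_n=W/(gu_n)$. Hence $d_{kl}=d(n_k,n_l)$ satisfies
\[
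g\,d_{kl}=\frac{u_{n_k}}{u_{n_l}}-\frac{u_{n_l}}{u_{n_k}}.
\]
We can therefore write $gd_{12}=2\sinh s$, $gd_{23}=2\sinh t$ and $gd_{13}=2\sinh(s+t)$, with $s,t\in\C$. Squaring the identity
\[
\sinh^2(s+t)-\sinh^2s-\sinh^2t=2\sinh s\,\sinh t\,\cosh(s+t),
\]
we obtain
\[
\big(d_{13}^2-d_{12}^2-d_{23}^2\big)^2-d_{12}^2d_{23}^2\big(4+g^2d_{13}^2\big)=0 .
\]
Since $\deg d_{13}=\deg d_{12}+\deg d_{23}+1$, the left side has the same top part as $d_{13}^4$.
\end{proof}

\noindent\textbf{Proof of Theorem \ref{four}.}
In Case 1, three resonant sites give two polynomials of disjoint types. In Case 2 with $W\neq0$, five resonant sites $n_1<\dots<n_5$ give polynomials of types $[n_1,n_3)$ and $[n_3,n_5)$. By Lemma \ref{type}, each choice of sites is possible for only finitely many $E$. In Case 2 with $W=0$, the solutions are proportional, and $n$ is resonant if and only if $u_n=0$. This means that $n+1$ is resonant in the sense of Case 1 with $g=0$, and we have already dealt with that situation. \qed

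\begin{lemma}\label{atoms}
For each $E$, the set $B$ of phases for which $E$ is an eigenvalue of $K_\theta$ has measure zero. In particular, $\rho$ has no atoms.
\end{lemma}

\begin{proof}
Let $\theta\in B$, with eigenfunction $\varphi$. Let $u$ be the solution that coincides with $\varphi$ on $n\geq0$, and in Case 2 let $\tilde u$ be the one that coincides with $\varphi$ on $n\leq0$. The eigenvalue equation at the origin says that $0$ is resonant. In Case 2 we have $\varphi_0\neq0$, since otherwise $\varphi$ would be an eigenfunction of $H_\theta$. Thus $W(u,\tilde u)=g\varphi_0^2\neq0$.

A solution that is square summable at a given end is unique up to a factor. So every $n$ with $\theta+n\alpha\in B$ is resonant for the same solutions. By Poincar\'e recurrence, almost every $\theta\in B$ has infinitely many such $n$. By Lemmas \ref{eqs} and \ref{type}, this is possible for only countably many $\theta$.
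\end{proof}

\section{Upper bounds on the averaged spectral measure}\label{upper}

\begin{theorem}\label{local}
For $\rho$-almost every $E\in\Sigma$,
\[
\lim_{\varepsilon\downarrow0}\frac{\varepsilon\,\Phi(E+i\varepsilon)}{L(E+i\varepsilon)}=0 .
\]
\end{theorem}

We first show that no single site carries a noticeable share of the weight $w$.

\begin{lemma}\label{spread}
Let $E\in\Sigma$ and $T>0$. There are $R\in\mathbb N$ and $\eta>0$ such that for all $\theta$ and all $z=E+i\varepsilon$ with $0<\varepsilon<\eta$,
\[
\sum_{|n|\leq R}w(\theta+n\alpha,z)\geq T\,w(\theta,z).
\]
\end{lemma}

\begin{proof}
Assume $\varepsilon\leq1$, and normalize the solution decaying at $+\infty$ by $|u_{-1}|^2+|u_0|^2=1$. Put $s_n=\sum_{k\geq n}|u_k|^2$, so that
\[
\frac{w(\theta+n\alpha,z)}{w(\theta,z)}=\frac{|u_n|^2}{|u_0|^2}\,\frac{s_0}{s_n}.
\]
For $n\geq0$ this ratio is at least $|u_n|^2$. For $n<0$ let $\sigma_n=\sum_{k=n}^0|u_k|^2$. Since $|u_0|^2\leq s_0$,
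\[
\frac{|u_0|^2s_n}{s_0}=|u_0|^2+\frac{|u_0|^2}{s_0}\big(\sigma_n-|u_0|^2\big)\leq\sigma_n ,
\]
so the ratio is at least $|u_n|^2/\sigma_n$. For $n\leq-2$ the difference equation gives $\sigma_n\leq C\sigma_{n+1}$. Therefore
\[
\frac{|u_n|^2}{\sigma_n}=1-\frac{\sigma_{n+1}}{\sigma_n}\geq c\ln\frac{\sigma_n}{\sigma_{n+1}},
\]
with absolute constants $C,c>0$. Summing, and using $\sigma_{-1}=1$, we get
\begin{equation}\label{Psi}
\sum_{|n|\leq R}\frac{w(\theta+n\alpha,z)}{w(\theta,z)}\geq\Psi_R:=\sum_{n=0}^R|u_n|^2+c\ln\sum_{n=-R}^0|u_n|^2 .
\end{equation}

Now regard $\Psi_R$ as a function of $z$, $\theta$ and an arbitrary unit vector $(u_{-1},u_0)\in\C^2$ of initial data. It is continuous, and nondecreasing in $R$. At $z=E$ it tends to infinity pointwise, by Lemma \ref{known}. By compactness there is an $R$ such that $\Psi_R>T$ at $z=E$ for all $\theta$ and all initial data. The same then holds for $z$ close to $E$.
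\end{proof}

\begin{lemma}\label{sparse}
Let $E\in\Sigma\setminus\mathcal E$ and $R\in\mathbb N$. There is $\eta>0$ such that for all $\theta$ and all $0<\varepsilon<\eta$, the inequality $|F(\theta+n\alpha,E+i\varepsilon)|>1/\eta$ holds for at most four integers $n\in[-R,R]$.
\end{lemma}

\begin{proof}
Otherwise there are $\theta_k\to\theta$, $\varepsilon_k\to0$ and five fixed sites $n$ at which $|F(\theta_k+n\alpha,E+i\varepsilon_k)|\to\infty$. Normalize the corresponding decaying solutions to have unit initial data at the origin. Along a subsequence they converge pointwise to nonzero solutions with phase $\theta$ and energy $E$. Multiplying \eqref{invF} by $u_n$, or by $u_n\tilde u_n$, and passing to the limit, we see that all five sites are resonant. This contradicts Theorem \ref{four}.
\end{proof}

\noindent\textbf{Proof of Theorem \ref{local}.}
Let $E\in\Sigma\setminus\mathcal E$ and $T>0$. Take $R$ from Lemma \ref{spread}, and $\eta$ so small that Lemmas \ref{spread} and \ref{sparse} both apply. For $z=E+i\varepsilon$ with $\varepsilon<\eta$, let $B=\{\theta:|F(\theta,z)|>1/\eta\}$. By the invariance of Lebesgue measure and \eqref{wbounds},
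\begin{align*}
T\int_Bw(\theta,z)\,d\theta&\leq\sum_{|n|\leq R}\int_Bw(\theta+n\alpha,z)\,d\theta\\
&=\int_\T w(\theta,z)\sum_{|n|\leq R}1_B(\theta-n\alpha)\,d\theta\leq8L(z).
\end{align*}
We use $\varepsilon\im F\leq w$ on $B$, and $\im F\leq1/\eta$ on its complement. This gives
\begin{equation}\label{almost}
\varepsilon\Phi(z)\leq\frac\varepsilon\eta+\frac8TL(z).
\end{equation}
By Lemma \ref{atoms}, $\rho(\mathcal E)=0$. Since $\Sigma$ has zero Lebesgue measure, the restriction of $\rho$ to $\Sigma$ is singular, and so $\Phi(E+i\varepsilon)\to\infty$ for $\rho$-almost every $E\in\Sigma$. For such $E$ and small $\varepsilon$, the term $\varepsilon/\eta$ is at most half of the left side of \eqref{almost}. Thus the upper limit in question is at most $16/T$, and $T$ is arbitrary. \qed

\section{Bounded polynomials. Proof of Theorem \ref{poly}}\label{bounded}

Let $J$ be the Jacobi matrix on $\ell^2(\Z)$ given by
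\[
(J\psi)(k)=b_k\psi(k+1)+b_{k-1}\psi(k-1).
\]
This is the chiral representation of \eqref{amo}, and its spectrum is $\Sigma$ \cite{bjk}. Indeed, let $(S\psi)(k)=\psi(k+1)$, and let $G$ be the multiplication by $e^{i\pi k\alpha}$. The unitaries $U=-iGS$ and $V=iG^{-1}S$ satisfy $VU=e(\alpha)UV$, and $J=U+U^*+V+V^*$. The operator $H_\theta$ has the same form for another such pair, and the irrational rotation algebra is simple \cite{dav}. Consequently,
\begin{equation}\label{norm}
\sup_\Sigma|D_m|=\|D_m(J)\|.
\end{equation}

Set
\[
\qb mj=\frac{b_1\cdots b_m}{(b_1\cdots b_j)(b_1\cdots b_{m-j})}\quad(0\leq j\leq m),\qquad P^m_k=b_kb_{k+1}\cdots b_{k+m-1}.
\]

\begin{lemma}\label{formula}
For $m\geq0$,
\[
(D_m(J)\psi)(k)=\sum_{j=0}^m\qb mj\,P^m_{k-j}\,\psi(k+m-2j).
\]
\end{lemma}

The proof is given in Appendix \ref{appA}.\footnote{Expanding $P^m_k$ in a Fourier series and taking absolute values gives $\|D_m(J)\|\leq\big(\sum_j\big|\qb mj\big|\big)^2$. This has the shape of the estimate in \cite{ly}, which led us to the formula, and we claim no novelty for Lemma \ref{formula}. The new point is the cancellation exploited below.}

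Fix $n$ satisfying \eqref{cond}, and let $q=q_n$, $\Delta=q_n\alpha-p_n$ and $A=\max(a_1,\dots,a_n)$. We may assume $q\geq2$. By \eqref{cf},
\begin{equation}\label{small}
q|\Delta|\leq1,\qquad Aq|\Delta|\leq\Lambda .
\end{equation}
In this section the constants in $\lesssim$ depend only on $\Lambda$.

For sequences $\xi,\xi'$ indexed by $\{0,\dots,q\}$, put $\hat\xi(y)=\sum_j\xi_je(jy)$, and define
\[
(Z(\xi,\xi')\psi)(k)=\sum_j\xi_j\,\hat\xi'((k-j)\alpha)\,\psi(k-2j),
\]
\[
\langle\xi|\xi'\rangle=\sup_{y\in\T,\ \pm}\ \sum_j|\xi_j|\,|\hat\xi'(y\pm j\alpha)| .
\]

\begin{lemma}\label{schur}
We have $\|Z(\xi,\xi')\|\leq\min\{\langle\xi|\xi'\rangle,\langle\xi'|\xi\rangle\}$.
\end{lemma}

\begin{proof}
The absolute row and column sums of $Z(\xi,\xi')$ are at most $\langle\xi|\xi'\rangle$, so the first bound is the Schur test. After the Fourier transform $\hat\psi(x)=\sum\psi(k)e(kx)$, the operator becomes
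\[
\hat\psi\longmapsto\sum_l\xi'_l\,\hat\xi(2x+l\alpha)\,\hat\psi(x+l\alpha),
\]
and the Schur test on $L^2(\T)$ gives the second bound.
\end{proof}

By the $q$-binomial theorem,
\[
f(y):=\prod_{k=0}^{q-1}\big(1-e(y+k\alpha)\big)=\sum_{j=0}^qc_je(jy),\qquad c_j=(-1)^je^{i\pi j(q-1)\alpha}\qb qj .
\]
Since $2\sin\pi x=ie^{-i\pi x}(1-e(x))$, we have $P^q_k=\omega e^{-i\pi qk\alpha}f(k\alpha)$, where $|\omega|=1$ and $\omega$ does not depend on $k$. Write $c^\zeta=(\zeta^jc_j)_j$. Lemma \ref{formula} now says that $D_q(J)$ is the product of a diagonal unitary, $Z(c^{\zeta_0},c)$ and $S^q$, where $\zeta_0=-e^{i\pi\alpha}$.

Let $r=e^{-1/q}$. The operator $Z(c^\zeta,c^{\zeta'})$ is a polynomial of degree at most $q$ in each of $\zeta$ and $\zeta'$. Applying the maximum principle to $(\zeta\zeta')^{-q}Z(c^\zeta,c^{\zeta'})$ on $|\zeta|,|\zeta'|\geq r$, we obtain
\begin{equation}\label{maxp}
\|D_q(J)\|\leq e^2\sup_{|\zeta|=|\zeta'|=r}\|Z(c^\zeta,c^{\zeta'})\|.
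\end{equation}
We will estimate $Z(\gamma,\gamma)$, where $\gamma=c^r$, using only bilinearity and Lemma \ref{schur}. The quantity $\langle\xi|\xi'\rangle$ does not change when $\xi_j$ and $\xi'_j$ are multiplied by characters of $j$. So the same estimate will hold for the supremum in \eqref{maxp}.

We have
\[
\hat\gamma=e^{\phi},\qquad \phi=S_qh,\qquad h(x)=\ln(1-re(x)),
\]
where the principal branch is used, so that $\int h=0$. Call a set $Y\subset\T$ a {\it $\nu$-cluster} if it lies in an arc of length $1/\nu$ and its points are at least $1/(2q)$ apart. The arithmetic input is the following lemma, proved in Appendix \ref{appB}.

\begin{lemma}\label{birk}
We have $\sup|S_qh'|\leq Cq$. If $1\leq t\leq\nu\leq q$ and $Y$ is a $\nu$-cluster, then
\[
\sum_{y\in Y}|S_th'(y)|\leq CAq\ln\frac{2q}\nu .
\]
Here $C$ is an absolute constant. In particular, $\sup|S_th'|\leq CAq$ for all $t\leq q$.
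\end{lemma}

\begin{lemma}\label{three}
The following estimates hold.
\begin{enumerate}
\item[i)] $\sup|\phi|\lesssim1$.
\item[ii)] If $1\leq\nu\leq q$, $|t|\leq\nu$ and $Y$ is a $\nu$-cluster, then
\[
\sum_{y\in Y}|\hat\gamma(y+t\alpha)-\hat\gamma(y)|\lesssim\ln\frac{2q}\nu .
\]
\item[iii)] $|\gamma_j|\leq|c_j|\lesssim|\Delta|/\|j\alpha\|$ for $1\leq j\leq q$.
\end{enumerate}
\end{lemma}

\begin{proof}
Since $q\alpha=\Delta$ modulo $1$, for $t\geq1$ we have
\begin{equation}\label{shift}
\phi(y+t\alpha)-\phi(y)=S_th(y+\Delta)-S_th(y)=\int_0^\Delta S_th'(y+x)\,dx .
\end{equation}
By Lemma \ref{birk} and \eqref{small}, this is $O(1)$ for $t\leq q$. The points $t\alpha$, $0\leq t<q$, are $2/q$-dense, and $|\phi'|\lesssim q$. Hence $\phi$ has bounded oscillation. Its mean is zero, and i) follows.

By i), $|\hat\gamma(y')-\hat\gamma(y)|\lesssim|\phi(y')-\phi(y)|$. For $t>0$ we get ii) from \eqref{shift}, Lemma \ref{birk} and \eqref{small}. For $t<0$ we apply this to $|t|$ and the cluster $Y+t\alpha$.

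For iii), note that $|b_{q-k}|=|1-e(k\alpha-\Delta)|$, so
\[
|c_j|=\frac{|\sin\pi\Delta|}{|\sin\pi j\alpha|}\prod_{k=1}^{j-1}\frac{|1-e(k\alpha-\Delta)|}{|1-e(k\alpha)|}.
\]
The identity $|1-re(x)|^2=(1-r)^2+r|1-e(x)|^2$ gives
\[
r^{1/2}|1-e(x)|\leq|1-re(x)|\leq r^{1/2}|1-e(x)|\exp\big(C(q\|x\|)^{-2}\big).
\]
Thus the product above is at most
\[
\exp\Big(\big|S_{j-1}h(\alpha-\Delta)-S_{j-1}h(\alpha)\big|+C\sum_{k=1}^{q-1}(q\|k\alpha\|)^{-2}\Big).
\]
The first term is bounded as in \eqref{shift}. The second is bounded because the points $0,\alpha,\dots,(q-1)\alpha$ are $1/(2q)$-separated.
\end{proof}

The bound iii) alone gives only $\sum|\gamma_j|\lesssim\ln q$. We remove the logarithm by a dyadic decomposition in $\|j\alpha\|$.

\medskip
\noindent\textbf{Proof of Theorem \ref{poly}.}
Consider the Fej\'er multipliers
\[
m_\nu(x)=\Big(\frac{\sin\pi\nu x}{\nu\sin\pi x}\Big)^2=\sum_{|t|<\nu}\kappa_\nu(t)e(tx),\qquad\kappa_\nu\geq0,\quad\sum_t\kappa_\nu(t)=1 .
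\]
Let $\nu$ run over $1,2,4,\dots,\nu_*$, where $\nu_*$ is the largest power of two not exceeding $q$. Set $\xi^\nu_j=(1-m_\nu(j\alpha))\gamma_j$. Then $\xi^1=0$, and
\begin{equation}\label{high}
\hat\xi^\nu(y)=\sum_{|t|<\nu}\kappa_\nu(t)\big(\hat\gamma(y)-\hat\gamma(y+t\alpha)\big).
\end{equation}

Let $\nu<\nu_*$, and put $\beta^\nu=\xi^{2\nu}-\xi^\nu$. We have
\[
m_\nu(x)-m_{2\nu}(x)=m_\nu(x)\sin^2\pi\nu x\lesssim\min\{(\nu\|x\|)^2,(\nu\|x\|)^{-2}\}.
\]
So $\beta^\nu_0=0$, and by Lemma \ref{three} iii),
\begin{equation}\label{beta}
|\beta^\nu_j|\lesssim|\Delta|\,\nu\,(1+\nu\|j\alpha\|)^{-3},\qquad1\leq j\leq q .
\end{equation}
Divide $\T$ into $2\nu$ equal arcs. As $j\alpha$, $1\leq j\leq q$, ranges over one arc, the points $y\pm j\alpha$ form a $2\nu$-cluster. By \eqref{high} and Lemma \ref{three} ii), the sums of $|\hat\xi^\nu|$ and of $|\hat\xi^{2\nu}|$ over such a cluster are $\lesssim\ln(q/\nu)$. The suprema of $(1+\nu\|x\|)^{-3}$ over the arcs have a bounded sum. Therefore \eqref{beta} and \eqref{small} give
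\[
\langle\beta^\nu|\xi^\nu\rangle+\langle\beta^\nu|\xi^{2\nu}\rangle\lesssim\frac\nu q\ln\frac q\nu .
\]
Now
\[
Z(\xi^{2\nu},\xi^{2\nu})-Z(\xi^\nu,\xi^\nu)=Z(\beta^\nu,\xi^{2\nu})+Z(\xi^\nu,\beta^\nu).
\]
We apply the first bound of Lemma \ref{schur} to the first term on the right, and the second bound to the second. Summing over dyadic $\nu<\nu_*$, we get
\begin{equation}\label{most}
\|Z(\xi^{\nu_*},\xi^{\nu_*})\|\lesssim\sum_\nu\frac\nu q\ln\frac q\nu\lesssim1 .
\end{equation}

It remains to restore $\beta^*=\gamma-\xi^{\nu_*}$. Since $|\gamma_0|,|\gamma_q|\leq1$ and $m_{\nu_*}(x)\lesssim(q\|x\|)^{-2}$,
\[
\sum_j|\beta^*_j|\lesssim1+q|\Delta|\sum_{j=1}^{q-1}(q\|j\alpha\|)^{-3}\lesssim1 .
\]
Both $\hat\gamma$ and $\hat\xi^{\nu_*}$ are bounded, by Lemma \ref{three} i) and \eqref{high}. By Lemma \ref{schur} again,
\[
Z(\gamma,\gamma)-Z(\xi^{\nu_*},\xi^{\nu_*})=Z(\beta^*,\gamma)+Z(\xi^{\nu_*},\beta^*)
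\]
has norm $\lesssim1$. Together with \eqref{most}, \eqref{maxp} and \eqref{norm}, this proves the theorem. \qed

\section{Covering the spectrum. Proof of Theorems \ref{half} and \ref{imp}}\label{cover}

Let $M\geq1$, and let $D$ be a monic polynomial of degree $q$ with all zeros in $[-4,4]$ and $\sup_\Sigma|D|\leq M$. For $E\in\Sigma$ the function $y\mapsto|D(E+iy)|$ is strictly increasing on $[0,\infty)$. So there is a unique $y(E)>0$ with
\[
|D(E+iy(E))|=2M .
\]

\begin{lemma}\label{carleson}
\begin{enumerate}
\item[i)] If $E_k\in\Sigma$, $y_k=y(E_k)$, and the intervals $[E_k-y_k,E_k+y_k]$ are pairwise disjoint, then
\[
\sum_kL(E_k+iy_k)\leq2^{11}\ln(5M).
\]
\item[ii)] For each $\varepsilon>0$ there is $q(\varepsilon,M)$ such that $\sup_\Sigma y\leq\varepsilon$ whenever $q\geq q(\varepsilon,M)$.
\end{enumerate}
\end{lemma}

\begin{proof}
i) Let $x_1,\dots,x_q$ be the zeros of $D$, and let $\Theta=D'/D=\sum_l(z-x_l)^{-1}$. Fix $z=E+iy$ with $E\in\Sigma$ and $y=y(E)$, and put $t_l=y^2/|z-x_l|^2$. Then
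\[
\frac14\geq\frac{|D(E)|^2}{|D(z)|^2}=\prod_l(1-t_l)\geq1-\sum_lt_l=1+y\im\Theta(z).
\]
Hence $y|\Theta(z)|\geq3/4$. Let $\Omega$ be the disc centered at $z$ of radius $\varrho=1/(4|\Theta(z)|)\leq y/3$. Its points are within hyperbolic distance $\ln2$ from $z$ in the upper half-plane. The function $-\Theta$ maps this half-plane to itself, and $L$ is positive and harmonic on it. By the Schwarz--Pick and Harnack inequalities, on $\Omega$ we have
\[
\tfrac12|\Theta(z)|\leq|\Theta|\leq2|\Theta(z)|,\qquad L\geq\tfrac12L(z).
\]
It follows that $\ln|D|$ differs from $\ln(2M)$ by at most $1/2$ on $\Omega$. So on $\Omega$ we have $M\leq|D|\leq4M$ and $|D'|\geq M/(8\varrho)$. With $dA$ denoting area,
\begin{equation}\label{low}
\int_\Omega L\,|D'|^2\,dA\geq\frac{\pi M^2}{128}\,L(z).
\end{equation}

On the other hand, by \eqref{thou}, for $|c|\leq4M$ we have
\[
\sum_{z':\,D(z')=c}L(z')=\int\ln|D(x)-c|\,dN(x)\leq\ln(5M),
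\]
where the roots are counted with multiplicity. Changing variables, we find
\begin{equation}\label{up}
\int_{\{|D|\leq4M\}}L\,|D'|^2\,dA\leq16\pi M^2\ln(5M).
\end{equation}
The discs corresponding to the points $E_k$ are disjoint, and $L\geq0$. Thus i) follows from \eqref{low} and \eqref{up}.

ii) The function $\Xi=qL-\ln(|D|/M)$ is superharmonic on $\C\setminus\Sigma$. It has nonnegative lower limits on $\Sigma$, and tends to $\ln M$ at infinity. Hence $\Xi\geq0$. It is harmonic on the complement of $[-4,4]$ in the Riemann sphere, so Harnack's inequality gives $\Xi(E+i\varepsilon)\leq C_\varepsilon\ln M$ for all $E\in\Sigma$. Therefore
\[
\ln\frac{|D(E+i\varepsilon)|}M\geq q\min_{x\in\Sigma}L(x+i\varepsilon)-C_\varepsilon\ln M ,
\]
which exceeds $\ln2$ for large $q$.
\end{proof}

\begin{theorem}\label{zero}
In both Cases 1 and 2, $\rho(\Sigma)=0$.
\end{theorem}

\begin{proof}
By \eqref{rec}, $D_m$ is the characteristic polynomial of the Jacobi matrix with zero diagonal and off-diagonal entries $b_1,\dots,b_{m-1}$. So its zeros lie in $[-4,4]$. By Theorem \ref{poly} there is $M=M(\alpha)\geq1$ such that $\sup_\Sigma|D_m|\leq M$ for infinitely many $m$.

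Fix $\tau>0$, and consider the closed sets
\[
\Sigma_l=\{E\in\Sigma:\ \varepsilon\Phi(E+i\varepsilon)\leq\tau L(E+i\varepsilon)\ \text{ for all }0<\varepsilon\leq1/l\}.
\]
They increase with $l$, and $\rho(\Sigma_l)\to\rho(\Sigma)$ by Theorem \ref{local}. Given $l$, use Lemma \ref{carleson} ii) to choose $D=D_m$, bounded by $M$ on $\Sigma$, for which $\sup_\Sigma y\leq1/l$. By the Vitali covering lemma there are points $E_k\in\Sigma_l$ such that the intervals $[E_k-y_k,E_k+y_k]$ are disjoint and their fivefold dilations cover $\Sigma_l$. By \eqref{Phi},
\[
\rho([E_k-5y_k,E_k+5y_k])\leq26\,y_k\Phi(E_k+iy_k)\leq26\,\tau L(E_k+iy_k).
\]
Lemma \ref{carleson} i) now gives $\rho(\Sigma_l)\leq26\cdot2^{11}\tau\ln(5M)$. Let $l\to\infty$, and then $\tau\to0$.
\end{proof}

\noindent\textbf{Proof of Theorem \ref{half}.}
By Theorem \ref{zero}, $\mu_\theta(\Sigma)=0$ for almost every $\theta$. The vector $\delta_0$ is cyclic for a half-line operator, so the spectral projection on $\Sigma$ vanishes. By Weyl's theorem, the spectrum of $K_\theta$ outside $\Sigma$ consists of isolated eigenvalues. At an energy outside $\Sigma$, a solution that is square summable at one end decays exponentially at that end \cite{df}. \qed

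\medskip
\noindent\textbf{Proof of Theorem \ref{imp}.}
The same argument applies once we know that $\delta_0$ is cyclic for almost every $\theta$. Let $\mathcal N$ be the orthogonal complement of the cyclic subspace of $\delta_0$ for $K_\theta$. It is invariant under $K_\theta$, and its elements vanish at the origin. Hence on $\mathcal N$ the operator $K_\theta$ coincides both with $H_\theta$ and with the restriction $H'$ of $H_\theta$ to $\ell^2(\Z\setminus\{0\})$. In particular, $\mathcal N$ reduces $H'$.

Now $H'$ is unitarily equivalent to $H^+_{\theta+\alpha}\oplus H^+_{\alpha-\theta}$, which has pure point spectrum for almost every $\theta$ by Theorem \ref{half}. For such $\theta$ the space $\mathcal N$ is spanned by eigenvectors of $H_\theta$. By Lemma \ref{known}, $\mathcal N=\{0\}$. \qed

\section{Proof of the corollary}\label{cor}

The transform $\hat\psi(\theta)(x)=\sum_y\psi(x,y)e(y\theta)$ identifies $\mathcal K$ with $\int_\T^\oplus K_\theta\,d\theta$.

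To prove i), let $X\subset\R$ be a Borel set of zero Lebesgue measure. We need to show that $1_X(K_\theta)=0$ for almost every $\theta$. For $X\cap\Sigma$ this is the content of Theorems \ref{half} and \ref{imp}. By analytic perturbation theory, the set
\[
\{(\theta,E):E\in\sigma(K_\theta)\setminus\Sigma\}
\]
is a countable union of graphs of real analytic functions on intervals. None of these functions is constant, by Lemma \ref{atoms}. So the preimage of $X$ under each of them has measure zero. Thus, for almost every $\theta$, the set $X\setminus\Sigma$ does not meet the spectrum of $K_\theta$.

To prove ii), note that
\[
\sup_t\|1_{\{|x|>R\}}e^{-it\mathcal K}\psi\|^2\leq\int_\T\sup_t\|1_{\{|x|>R\}}e^{-itK_\theta}\hat\psi(\theta)\|^2\,d\theta .
\]
When $K_\theta$ has pure point spectrum, the orbit $\{e^{-itK_\theta}\hat\psi(\theta)\}_{t\in\R}$ is precompact, so the integrand tends to zero as $R\to\infty$. It is bounded by $\|\hat\psi(\theta)\|^2$, and we conclude by dominated convergence. \qed

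\appendix

\section{The product formula}\label{appA}

We prove Lemma \ref{formula}. Let $X_m$ be the operator on its right side. The only possibly nonzero entries of $X_m$ are
\[
X_m(k+j,\,k+m-j)=\qb mj\,P^m_k,\qquad k\in\Z,\quad0\leq j\leq m .
\]
Clearly $X_0=I$ and $X_1=J$. By \eqref{rec}, it suffices to check that $JX_m=X_{m+1}+b_m^2X_{m-1}$ for $m\geq1$.

Consider the entry $(k+j,\,k+m+1-j)$, where $0\leq j\leq m+1$; all other entries vanish on both sides. We set $\qb mj=0$ for $j\notin[0,m]$. Each of the four terms contains the factor $P^{m-1}_{k+1}$, so it is enough to prove that
\begin{equation}\label{need}
\qb mj\,b_{k+j}b_{k+m}+\qb m{j-1}\,b_{k+j-1}b_k=\qb{m+1}j\,b_kb_{k+m}+b_m^2\qb{m-1}{j-1}.
\end{equation}
This is obvious for $j=0$ and $j=m+1$. For $1\leq j\leq m$ put $l=m+1-j$. After multiplication by $(b_1\cdots b_j)(b_1\cdots b_l)/(b_1\cdots b_m)$, \eqref{need} becomes
\[
b_{k+m}\big(b_lb_{k+j}-b_{j+l}b_k\big)+b_jb_{k+j-1}b_k=b_mb_jb_l .
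\]
The last equality follows from the two trigonometric identities
\[
b_lb_{k+j}-b_{j+l}b_k=-b_jb_{k-l},\qquad b_{k+j-1}b_k-b_{k-l}b_{k+m}=b_mb_l ,
\]
both of which are immediate from $b_sb_t=2\cos\pi(s-t)\alpha-2\cos\pi(s+t)\alpha$. \qed

\section{Birkhoff sums}\label{appB}

We prove Lemma \ref{birk}. All constants here are absolute. Since $r=e^{-1/q}$,
\begin{equation}\label{hder}
|h'(x)|\lesssim\min\{q,\|x\|^{-1}\},\qquad|h''(x)|\lesssim\|x\|^{-2}.
\end{equation}
A {\it block of level $m$} is a set $B$ of $q_m$ consecutive integers. Put $d_B(y)=\min_{k\in B}\|y+k\alpha\|$. We claim that
\begin{equation}\label{block}
\Big|\sum_{k\in B}h'(y+k\alpha)\Big|\lesssim q_m+\min\{q,d_B(y)^{-1}\}.
\end{equation}
Indeed, let $x_0=1/(4q_m)$. By \eqref{cf}, at most one of the points $y+k\alpha$ lies in $(-x_0,x_0)$, and its contribution is bounded by \eqref{hder}. The function $h'1_{\{\|x\|\geq x_0\}}$ has variation $\lesssim q_m$. Its integral is $h(-x_0)-h(x_0)=-2i\im h(x_0)$, which is bounded. So the Denjoy--Koksma inequality bounds the remaining terms by $Cq_m$. For $m=n$, \eqref{block} gives $\sup|S_qh'|\lesssim q$.

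Now let $1\leq t\leq\nu\leq q$. The greedy algorithm gives $t=\sum_{m\leq n}t_mq_m$, with
\[
0\leq t_m\leq A,\qquad\sum_{m'\leq m}t_{m'}q_{m'}<q_{m+1}.
\]
Divide $\{0,\dots,t-1\}$ into $t_m$ blocks of each level $m$, placed in increasing order of level. Let $Y$ be a nonempty $\nu$-cluster, fix $y_0\in Y$, and put $M=q/\nu$. Then $\#Y\leq3M$. The terms $q_m$ in \eqref{block}, summed over all blocks and over $Y$, give at most $3Mt\leq3q$.

For the other terms we show that each of our blocks satisfies
\begin{equation}\label{clus}
\sum_{y\in Y}\min\{q,d_B(y)^{-1}\}\lesssim M\ln(2M)\min\{\nu,d_B(y_0)^{-1}\}.
\end{equation}

Case 1: $d_B(y_0)\geq2/\nu$. Then $d_B(y)\geq d_B(y_0)/2$ for all $y\in Y$, and \eqref{clus} follows.

Case 2: $d_B(y_0)<2/\nu$. For each $y\in Y$, the minimum $d_B(y)$ is attained at some $k\in B$ with $\|y_0+k\alpha\|\leq4/\nu$. Since $q_m\leq\nu$, by \eqref{cf} there are $O(1)$ such $k$. For each of them, the separation of $Y$ gives
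\[
\sum_{y\in Y}\min\{q,\|y+k\alpha\|^{-1}\}\lesssim q\ln(2M)=M\nu\ln(2M).
\]
This again implies \eqref{clus}.

Finally,
\[
\sum_B\min\{\nu,d_B(y_0)^{-1}\}=\int_0^\nu\#\{B:d_B(y_0)<1/x\}\,dx .
\]
Fix $x\in(0,\nu)$. The blocks whose level satisfies $q_{m+1}\leq x/4$ together form an initial segment of length less than the largest of these $q_{m+1}$. By \eqref{cf}, the corresponding points $y_0+k\alpha$ are more than $2/x$ apart. So at most one of these blocks has $d_B(y_0)<1/x$. The other blocks have $q_{m+1}>x/4$ and $q_m\leq\nu$. There are $O(1+\ln(\nu/x))$ such levels, with at most $A$ blocks on each. Hence the integral is $\lesssim A\nu$.

Combining this with \eqref{block} and \eqref{clus}, we obtain
\[
\sum_{y\in Y}|S_th'(y)|\lesssim q+M\ln(2M)\,A\nu\lesssim Aq\ln\frac{2q}\nu .
\]
The last statement of the lemma is the case where $\nu=q$ and $Y$ is a single point. \qed

\end{document}
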